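\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\D}{\mathbb D}
\newcommand{\Ds}{\mathbb D^{*}}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H_{+}}
\newcommand{\Hm}{\mathbb H_{-}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\BMOA}{\mathrm{BMOA}}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\Lp}{\mathcal L_p}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\osc}{\operatorname{osc}}
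\newcommand{\dist}{\operatorname{dist}}
\newcommand{\length}{\operatorname{length}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The chord-arc threshold in conformal welding]
{The chord-arc threshold in conformal welding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be the conformal welding of a Jordan curve $\Gamma$. By a theorem of
David, $\Gamma$ is chord-arc when $h$ is $L$-bi-Lipschitz with $L$ close to
one. By examples of Semmes and Bishop, $\Gamma$ need not be rectifiable when
$L$ is large. We prove that the transition takes place exactly at
$L=e^{\pi}$. Below this value every welding curve is chord-arc. At this value
the curve has dimension one but is generically not rectifiable, and above it
the dimension can exceed one. More generally, for every $L$ we compute the
extremal integral means of all real orders. The derivative of the Riemann map
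lies in $H^p$ for $p<\frac12+\frac12(\pi/\log L)^2$, and this range is
optimal. The proof rests on a new monotonicity formula along the level curves
of Green's function. As applications, we find the sharp bi-Lipschitz constant
in Semmes's invertibility problem on BMOA, and we answer a question of Liu and
Shen on harmonic quasiconformal mappings in the negative.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:introduction}

We write $\D$ for the unit disk, $\T$ for its boundary, and $\Ds$ for the
complement of $\overline\D$ in the Riemann sphere. A Jordan curve
$\Gamma\subset\C$ has a bounded side $\Omega_+$ and an unbounded side
$\Omega_-$. Choose conformal maps $g:\D\to\Omega_+$ and $f:\Ds\to\Omega_-$
with $f(\infty)=\infty$, and translate $\Gamma$ so that $g(0)=0$. The
sense-preserving circle homeomorphism
\begin{equation}\label{eq:welding}
 h=f^{-1}\circ g\big|_{\T}
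\end{equation}
is the \emph{conformal welding} of $\Gamma$. It compares the harmonic measures
$\omega_+$ and $\omega_-$ of the two sides, taken at $0$ and $\infty$: if $h$
is absolutely continuous, then $|h'|=(d\omega_-/d\omega_+)\circ g$. Every
quasisymmetric $h$ is the welding of a quasicircle, which is unique up to a
M\"obius map \cite{Ahlfors}. The curve is \emph{chord-arc} if it is
rectifiable and any two of its points $z_1,z_2$ bound a subarc of length at
most $M|z_1-z_2|$, for a fixed $M$. Jerison and Kenig \cite{JK} asked how this
property can be recognized from $h$.

The welding of a chord-arc curve satisfies $|h'|\in A_\infty$, by
Lavrentiev's theorem. This condition describes the larger class of
Bishop--Jones quasicircles \cite{AZ,BJ}. In the other direction, David
\cite{David} proved that $\Gamma$ is chord-arc if $\log|h'|$ is small in
$\BMO$. Call $h$ \emph{$L$-bi-Lipschitz} if it is absolutely continuous and
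$L^{-1}\le|h'|\le L$ almost everywhere. David's theorem applies when $L$ is
close enough to $1$. Some restriction on $L$ is needed, since Semmes
\cite{Semmes} found a bi-Lipschitz welding whose curve is not rectifiable, and
Bishop \cite{Bishop} found one whose curve has Hausdorff dimension greater
than one. A single jump of $|h'|$ does no harm, whatever its size, because it
only produces a logarithmic spiral \cite{KNS}.

Recently Liu \cite{Liu} obtained an operator criterion. Let $P_+$ be the Riesz
projection and put
\[
 A_hu=P_+(u\circ h),\qquad u\in\BMOA/\C.
\]
Semmes had asked when this operator is invertible. Liu proved that, for
$|h'|\in A_\infty$, it is invertible if and only if $\Gamma$ is chord-arc, and
that closed range together with a finite-dimensional kernel already forces the
chord-arc condition \cite[Theorems 1.1 and 1.2]{Liu}. Thus the problems of
Jerison--Kenig and of Semmes are equivalent. The equivalence does not tell us
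how large $\log|h'|$ may be before both properties fail.

Our first result answers this question. We write $\osc u$ for the essential
supremum of $u$ minus its essential infimum. A property is \emph{generic}
among $L$-bi-Lipschitz maps if it holds on a dense $G_\delta$ subset of this
compact class, in the uniform topology.

\begin{theorem}[The chord-arc threshold]\label{thm:threshold}
Let $h$ be a bi-Lipschitz homeomorphism of $\T$ with welding curve $\Gamma$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If
\begin{equation}\label{eq:two-pi}
 \osc\log|h'|<2\pi,
\end{equation}
then $\Gamma$ is chord-arc, with a constant depending only on this
oscillation. In particular, this is the case if $h$ is $L$-bi-Lipschitz with
$L<e^\pi$.
\item If $h$ is $e^\pi$-bi-Lipschitz, then $\dim_H\Gamma=1$. For a generic such
$h$, the curve $\Gamma$ is not rectifiable.
\item For every $L>e^\pi$ there is an $L$-bi-Lipschitz $h$ with
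$\dim_H\Gamma>1$.
\end{enumerate}
\end{theorem}

In terms of harmonic measure, a Jordan curve satisfying
$a\,\omega_+\le\omega_-\le b\,\omega_+$ with $b/a<e^{2\pi}$ must be chord-arc,
and $b/a=e^{2\pi}$ does not even imply finite length. No rectifiability,
flatness or regularity is assumed in advance. Condition \eqref{eq:two-pi} is
not necessary, as a polygon shows, but it is the best possible condition on
the size of $\log|h'|$. We know of no earlier explicit value for this
threshold. The same constant governs weldings of the real line; see
Section~\ref{sec:local}. Liu's theorems now give the following consequence.

\begin{corollary}[Semmes's operator]\label{cor:semmes}
If \eqref{eq:two-pi} holds, then $A_h$ is an isomorphism of $\BMOA/\C$. For a
generic $e^\pi$-bi-Lipschitz $h$, either $A_h$ has an infinite-dimensional
kernel or its range is not closed.
\end{corollary}

The number $e^\pi$ comes from an extremal problem which can be solved
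completely. For $p\in\R$ put
\[
 \M_p(h)=\sup_{0<r<1}\frac1{2\pi}\int_0^{2\pi}
 \left|\frac{re^{ix}g'(re^{ix})}{g(re^{ix})}\right|^p dx .
\]
This quantity depends only on $h$. For $p>0$ it is finite exactly when $g'$
belongs to the Hardy space $H^p$.

\begin{theorem}[Sharp integral means]\label{thm:means}
Let $\beta>0$ and
\[
 p_\beta=\frac12+\frac{\pi^2}{2\beta^2}.
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every real $p<p_\beta$,
\begin{equation}\label{eq:sharp}
 \boxed{\quad
 \sup_{h\ e^\beta\text{-bi-Lipschitz}}\M_p(h)
 =\frac{\cosh\bigl(\frac12\beta(p-1)\bigr)}
 {\cos\bigl(\frac12\beta\sqrt{2p-1}\bigr)}.\quad}
\end{equation}
\item If $h$ is bi-Lipschitz and $\osc\log|h'|\le2\beta$, then $g'\in H^p$ for
$0<p<p_\beta$. For a generic $e^\beta$-bi-Lipschitz $h$, one has
$g'\notin H^{p_\beta}$.
\end{enumerate}
\end{theorem}

For $p<\frac12$ the cosine in \eqref{eq:sharp} has an imaginary argument and
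is a hyperbolic cosine. Note that $p_\beta>1$ precisely when $\beta<\pi$. In
this range the case $p=1$ is the sharp length inequality
\begin{equation}\label{eq:length}
 \int_\Gamma\frac{|dw|}{|w|}\le\frac{2\pi}{\cos(\beta/2)}.
\end{equation}
At the other extreme, $g'\in H^{1/2}$ for every bi-Lipschitz welding, and no
larger exponent works for all of them. The theorem may be viewed as a boundary
counterpart of Astala's sharp higher integrability theorem \cite{Astala}. It
differs in nature from the recent bounds for the universal integral means
spectrum \cite{BIPS}, which concern growth rates and involve only one side of
the curve.

The upper bounds follow from a monotonicity formula. The integral means of
$zg'/g$ increase with $r$. We show that they decrease once they are weighted
by a suitable function of the welding of the level curve $g(r\T)$. For
$0<r\le1$ let $f_r$ map $\Ds$ conformally onto the exterior of $g(r\T)$,
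fixing $\infty$, and put $h_r(\zeta)=f_r^{-1}(g(r\zeta))$.

\begin{theorem}[Monotonicity formula]\label{thm:monotone}
Let $\Gamma$ be an analytic Jordan curve, let $p\in\R$, and let
$J\subset(0,\infty)$ be a compact interval containing the values of $|h'|$.
Suppose that $m$ is a positive solution on $J$ of
\begin{equation}\label{eq:ode}
 s^2m''(s)+ps\,m'(s)+\frac{p^2}4m(s)=0 .
\end{equation}
Then every $|h_r'|$ takes its values in $J$, and
\[
 r\longmapsto\frac1{2\pi}\int_0^{2\pi}
 \left|\frac{re^{ix}g'(re^{ix})}{g(re^{ix})}\right|^p
 m\bigl(|h_r'(e^{ix})|\bigr)\,dx
\]
is nonincreasing on $(0,1]$, with limit $m(1)$ as $r\to0$.
\end{theorem}

For $p=1$ the solutions of \eqref{eq:ode} are multiples of
$\cos(\frac12\log s-c)$. Such a function stays positive on an interval of
length $2\pi$ in the variable $\log s$, and this is the source of
\eqref{eq:two-pi}. To prove the theorem we differentiate in $r$, using the
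Loewner--Kufarev variation of the exterior map. The derivative is a double
integral against a positive kernel, and its integrand has a sign by an
elementary two-point inequality. Viklund and Wang \cite{VW} proved that the
Loewner energy is monotone along the same level curves; that result is not
used here. The idea of reducing a sharp estimate to a special function is
Burkholder's \cite{Burkholder}.

For the lower bounds we superpose many small oscillations of widely separated
frequencies. Heuristically, $\frac12\log|h'|$ then moves like a Brownian
motion, and the constant $1/\cos(\beta/2)$ in \eqref{eq:length} is the
expectation of $e^{\tau/2}$, where $\tau$ is the exit time from
$(-\beta/2,\beta/2)$. The proof itself uses no probability. Constructions over
many scales already underlie the examples in \cite{Bishop,Semmes}, and our use
of Baire's theorem follows a pattern familiar from differential inclusions
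\cite{Kirchheim}.

The construction also controls the conjugate function of $|h'|$. Kalaj and
Pavlovi\'c \cite{KP} showed that a homeomorphism of $\R$ has a harmonic
quasiconformal extension to the upper half-plane exactly when it is
bi-Lipschitz and its derivative has a bounded Hilbert transform. Liu and Shen
\cite[Section 6]{LS} asked whether all these maps are weldings of chord-arc
curves. They are not.

\begin{theorem}[Harmonic quasiconformal weldings]\label{thm:harmonic}
For every $L>e^\pi$ there is an $L$-bi-Lipschitz increasing homeomorphism of
$\R$ which extends to a harmonic quasiconformal homeomorphism of the upper
half-plane, and whose welding curve is not locally rectifiable.
\end{theorem}

Section~\ref{sec:prelim} collects standard facts on welding.
Section~\ref{sec:monotone} proves the monotonicity formula and the upper
bounds for the integral means, and Section~\ref{sec:local} deduces the
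chord-arc condition from them. The lower bounds and
Theorem~\ref{thm:harmonic} are proved in Section~\ref{sec:sharp}.
Section~\ref{sec:dimension} treats Hausdorff dimension and completes the proof
of Theorem~\ref{thm:threshold}.

The letters $C$ and $c$ stand for positive constants that need not be the same
at each occurrence. We denote the upper and lower half-planes by $\Hp$ and
$\Hm$. Periodic always means $2\pi$-periodic.

\section{Preliminaries}\label{sec:prelim}

\subsection{Welding on the real line}
Let $\K_\beta$ be the set of increasing $e^\beta$-bi-Lipschitz homeomorphisms
$\psi$ of $\R$ with $\psi(0)=0$. It is compact for locally uniform
convergence. For $\psi\in\K_\beta$ the map
\[
 E_\psi(x+iy)=\psi(x)+iy
\]
is $e^\beta$-quasiconformal. Let $G_\psi$ be the quasiconformal homeomorphism
of $\C$ which fixes $0$ and $2\pi$, is conformal in $\Hp$, and has the same
complex dilatation as $E_\psi$ in $\Hm$. Then
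$F_\psi=G_\psi\circ E_\psi^{-1}$ is conformal in $\Hm$, and
\begin{equation}\label{eq:line-welding}
 G_\psi=F_\psi\circ\psi\quad\text{on }\R.
\end{equation}
Thus $G_\psi(\R)$ is the welding curve of $\psi$. Since quasicircles are
conformally removable, the two conformal maps are determined by
\eqref{eq:line-welding} up to a common complex affine map.

The maps $G_\psi$, $\psi\in\K_\beta$, are uniformly quasisymmetric on $\C$.
They and their inverses form normal families whose limits are quasiconformal
homeomorphisms. These facts can be found in \cite{Ahlfors,AIM}. For an
interval $I=[a,b]$ we write
\[
 \delta_\psi(I)=|G_\psi(b)-G_\psi(a)|.
\]

\begin{lemma}\label{lem:basic}
The following statements hold for maps in $\K_\beta$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\psi_k\to\psi$ locally uniformly, then $G_{\psi_k}\to G_\psi$ and
$F_{\psi_k}\to F_\psi$ locally uniformly in $\C$.
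\item Let $\ell_1,\ell_2$ be increasing real affine maps and let
$\widetilde\psi=\ell_1\circ\psi\circ\ell_2$ fix $0$. On $\overline\Hp$, the map
$G_{\widetilde\psi}$ is $G_\psi\circ\ell_2$ followed by a complex affine map.
\item If $\psi_1'=\psi_2'$ almost everywhere on an open interval $I$, then
$G_{\psi_1}\circ G_{\psi_2}^{-1}$ is conformal on $G_{\psi_2}(I\times\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $G$ be a subsequential limit of $G_{\psi_k}$. It is
quasiconformal and is conformal in $\Hp$. The map $G\circ E_\psi^{-1}$ is the
corresponding limit of $F_{\psi_k}$, so it is conformal in $\Hm$. Hence $G$
has the dilatation and the normalization of $G_\psi$, and $G=G_\psi$. Part (b)
follows from the uniqueness of the welding. In (c) the two maps have the same
dilatation on $I\times\R$.
\end{proof}

Suppose that $\psi$ is real-analytic. Then $F_\psi\circ\psi$ is defined
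slightly below $\R$ and continues $G_\psi|_{\Hp}$ conformally across $\R$. In
this case $G_\psi'$ on $\R$ denotes the derivative of the continuation, which
does not vanish.

\subsection{Periodic weldings and integral means}
Rotating $h$ does not change $g$, so we may assume $h(1)=1$. Write
$h(e^{ix})=e^{i\varphi(x)}$, where $\varphi(0)=0$ and $\varphi(x)-x$ is
periodic. We call such a map $\varphi$ a \emph{lift}. Note that
$\varphi'(x)=|h'(e^{ix})|$ has mean value $1$.

Put $G=G_\varphi$ and $F=F_\varphi$. The dilatation of $G$ is periodic, so $G$
conjugates the translation by $2\pi$ to an affine map without fixed points.
The normalization then gives $G(z+2\pi)=G(z)+2\pi$, and the same holds for
$F$. Up to a common constant factor, the maps in \eqref{eq:welding} are
therefore
\[
 g(e^{iz})=e^{iG(z)},\qquad f(e^{iz})=e^{iF(z)}.
\]
In particular $G'(z)=wg'(w)/g(w)$ for $w=e^{iz}$, and
\begin{equation}\label{eq:means-G}
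 \M_p(\varphi):=\M_p(h)
 =\sup_{y>0}\frac1{2\pi}\int_0^{2\pi}|G'(x+iy)|^p\,dx .
\end{equation}
The harmonic function $\log|G'|$ has mean value zero on horizontal lines in
$\Hp$. The function $|G'|^p$ is subharmonic for every real $p$. If $\varphi$
is real-analytic, the supremum in \eqref{eq:means-G} is thus the mean value
for $y=0$.

By Lemma~\ref{lem:basic}(a), $\M_p$ is lower semicontinuous on the lifts in
$\K_\beta$. Since $g(z)/z$ is continuous and zero-free on $\overline\D$, for
$p>0$ we have $\M_p(h)<\infty$ if and only if $g'\in H^p$. Finally, $\Gamma$
is rectifiable if and only if $g'\in H^1$; see \cite{Pommerenke}.

\subsection{A nonlocal Dirichlet form}
Let $|D|$ be the Fourier multiplier $e^{ikx}\mapsto|k|e^{ikx}$. For a
real-analytic lift $\varphi$ with $\varphi'>0$ and a smooth periodic function
$u$, put
\[
 \Lambda u=\varphi'\cdot\bigl(|D|(u\circ\varphi^{-1})\bigr)\circ\varphi .
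\]
Douglas's formula for the Dirichlet integral and a change of variables give
\begin{equation}\label{eq:form}
 \E(u,v):=\int_0^{2\pi}u\,\Lambda v\,dx
 =\int_0^{2\pi}\!\!\int_0^{2\pi}
 \bigl(u(x)-u(y)\bigr)\bigl(v(x)-v(y)\bigr)k(x,y)\,dx\,dy,
\end{equation}
where
\[
 k(x,y)=\frac{\varphi'(x)\varphi'(y)}
 {8\pi\sin^2\frac12\bigl(\varphi(x)-\varphi(y)\bigr)}>0 .
\]
Let $P$ be bounded, periodic and holomorphic in $\Hm$, and smooth up to $\R$.
Expanding $P$ in the functions $e^{-ikz}$, $k\ge0$, we find on $\R$ that
\begin{equation}\label{eq:CR}
 (\Re P\circ\varphi)'=\Lambda(\Im P\circ\varphi),
 \qquad
 (\Im P\circ\varphi)'=-\Lambda(\Re P\circ\varphi).
\end{equation}

\section{Monotonicity along level curves}\label{sec:monotone}

\subsection{A two-point inequality}
For a solution $m$ of \eqref{eq:ode}, put
\begin{equation}\label{eq:UV}
 U(s)=s^pm(s),\qquad V(s)=s^pm'(s).
\end{equation}

\begin{lemma}[Two-point inequality]\label{lem:two-point}
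Let $m$ be a positive solution of \eqref{eq:ode} on $J$. For all
$s_1,s_2\in J$ and $W_1,W_2\in\R$,
\begin{multline}\label{eq:two-point}
 \bigl(U(s_1)e^{W_1}-U(s_2)e^{W_2}\bigr)(W_1-W_2)\\
 \ge\bigl(V(s_1)e^{W_1}-V(s_2)e^{W_2}\bigr)(s_1-s_2).
\end{multline}
\end{lemma}

\begin{proof}
The case $s_1=s_2$ is clear. Otherwise, reduction of order shows that
\[
 m(s)\int_{s_1}^{s}\frac{dt}{t^pm(t)^2}
 \qquad\text{and}\qquad
 m(s)\int_{s}^{s_2}\frac{dt}{t^pm(t)^2}
\]
solve \eqref{eq:ode}. Their sum is a nonzero constant multiple of $m$. Thus
$m$ is the sum of two solutions, each of which vanishes at one of the points
$s_1,s_2$ and is positive on the rest of the closed interval between them.
Inequality \eqref{eq:two-point} is linear in $m$ and symmetric in the two
indices. It is therefore enough to prove it for a solution $m$ which vanishes
at $\sigma=s_2$ and is positive on the rest of that interval. Adding a
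constant to $W_1$ and $W_2$, we may also take $W_2=0$.

For $s\ne\sigma$ in the interval, put
\[
 q(s)=\frac{V(\sigma)(s-\sigma)}{U(s)}.
\]
This is positive, because $m'(\sigma)$ is nonzero and has the sign of
$s-\sigma$. Write $s=s_1$ and $W=W_1$, and divide \eqref{eq:two-point} by
$U(s)e^W$. It becomes
\[
 W+q(s)e^{-W}\ge(s-\sigma)\frac{m'(s)}{m(s)}.
\]
The minimum of the left side over $W$ is $1+\log q(s)$. So we must show that
\[
 \Theta(s)=1+\log q(s)-(s-\sigma)\frac{m'(s)}{m(s)}\ge0 .
\]
As $s\to\sigma$, both $q(s)$ and $(s-\sigma)m'(s)/m(s)$ tend to $1$. Hence
$\Theta(s)\to0$. Put
\[
 Q(s)=\frac{m'(s)}{m(s)}+\frac p{2s}.
\]
Equation \eqref{eq:ode} says precisely that $(m'/m)'=-Q^2$. Consequently,
\[
 \Theta'(s)=\frac1{s-\sigma}-2Q(s)+(s-\sigma)Q(s)^2
 =\frac{\bigl(1-(s-\sigma)Q(s)\bigr)^2}{s-\sigma}.
\]
Thus $\Theta$ does not decrease as $s$ moves away from $\sigma$, and
$\Theta\ge0$.
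\end{proof}

\subsection{The evolution of the welding}
Let $\Gamma$ be analytic, and let $G$ be as in Section~\ref{sec:prelim}. For
$t\ge0$ put $G_t(z)=G(z+it)$. Let $F_t$ be the conformal map of $\Hm$ onto the
domain below $G_t(\R)$ with $F_t(z+2\pi)=F_t(z)+2\pi$ and $F_t(0)=G_t(0)$.
Then $\varphi_t=F_t^{-1}\circ G_t$ is the lift of $h_r$ for $r=e^{-t}$, with a
suitable rotation of $f_r$.

The curves $r^{-1}g(r\T)$, $0\le r\le1$, form a smooth family of smooth Jordan
curves, and the member for $r=0$ is a circle. By Schauder theory, their
Green's functions and normalized exterior Riemann maps depend smoothly on $r$,
up to the boundary. All the functions below are therefore smooth in $(x,t)$.
Define on $\R$
\[
 s=\varphi_t',\qquad X=\log|G_t'|,\qquad Y=\log|F_t'|\circ\varphi_t .
\]
Then $X=Y+\log s$, and
\begin{equation}\label{eq:limit}
 s\to1,\quad X\to0\qquad\text{uniformly as }t\to\infty.
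\end{equation}
Let $\Lambda_t$ and $\E_t$ be the operator and the form associated with
$\varphi_t$.

\begin{lemma}[Evolution equations]\label{lem:evolution}
One has
\[
 \partial_ts=-\Lambda_ts,\qquad \partial_tX=\Lambda_tY .
\]
\end{lemma}

\begin{proof}
The function $P=\partial_tF_t/F_t'$ is bounded, periodic and holomorphic in
$\Hm$. Differentiate $G_t=F_t\circ\varphi_t$ in $t$, use
$\partial_tG_t=iG_t'$, and divide by $F_t'\circ\varphi_t$. This gives
\[
 is=P\circ\varphi_t+\partial_t\varphi_t .
\]
Hence $\Im P\circ\varphi_t=s$ and
$\partial_t\varphi_t=-\Re P\circ\varphi_t$. The first identity in
\eqref{eq:CR} now yields $\partial_ts=-\Lambda_ts$.

Let $\theta$ be a continuous branch of $\arg G_t'$ on $\R$. Since
$\partial_t\log G_t'=i\partial_x\log G_t'$, we have
$\partial_tX=-\partial_x\theta$. Since $s>0$, the function $\theta$ is also a
branch of $\arg F_t'\circ\varphi_t$. The second identity in \eqref{eq:CR},
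applied to $\log F_t'$, gives $\partial_x\theta=-\Lambda_tY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Let $\chi\ge0$ be a smooth convex function which vanishes exactly on $J$. By
Lemma~\ref{lem:evolution} and \eqref{eq:form},
\[
 \frac d{dt}\int_0^{2\pi}\chi(s)\,dx=-\E_t\bigl(\chi'(s),s\bigr)\le0 .
\]
The integral is zero for $t=0$. So $s$ takes its values in $J$ for all $t$.

Put $W=pY$, so that $e^{pX}=s^pe^W$. In the notation \eqref{eq:UV},
\begin{align*}
 \frac d{dt}\int_0^{2\pi}e^{pX}m(s)\,dx
 &=\int_0^{2\pi}e^{pX}\bigl(p\,m(s)\Lambda_tY-m'(s)\Lambda_ts\bigr)\,dx\\
 &=\E_t\bigl(U(s)e^W,W\bigr)-\E_t\bigl(V(s)e^W,s\bigr).
\end{align*}
Write the last line as a double integral by \eqref{eq:form}. The integrand is
the positive kernel $k$ times the difference of the two sides of
\eqref{eq:two-point}. It is nonnegative by Lemma~\ref{lem:two-point}. The
integral of $e^{pX}m(s)$ is thus nondecreasing in $t=-\log r$, and it tends to
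$2\pi m(1)$ by \eqref{eq:limit}.
\end{proof}

\subsection{Upper bounds for the integral means}

\begin{proposition}\label{prop:upper}
Let $h$ be bi-Lipschitz and let $p<p_\beta$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\osc\log|h'|\le2\beta$, then $\M_p(h)\le C(\beta,p)$.
\item If $h$ is $e^\beta$-bi-Lipschitz, then $\M_p(h)$ is at most the right
side of \eqref{eq:sharp}.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J$ be a compact interval containing the values of $\varphi'$, and let $m$
be a positive solution of \eqref{eq:ode} on $J$. Note that $1\in J$. We claim
that
\begin{equation}\label{eq:general-upper}
 \M_p(h)\le\frac{m(1)}{\min_Jm}.
\end{equation}
For real-analytic $\varphi$ this follows from Theorem~\ref{thm:monotone}. In
general, the Fej\'er means of $\varphi'$ take values in $J$. Their primitives
are real-analytic lifts which converge uniformly to $\varphi$, so
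\eqref{eq:general-upper} follows by lower semicontinuity.

Put $\mu=\sqrt{2p-1}$. The characteristic exponents of \eqref{eq:ode} are
$\frac12(1-p\pm i\mu)$. The condition $p<p_\beta$ means that $\mu$ is
imaginary or that $0\le\mu\beta<\pi$. Hence
\begin{equation}\label{eq:mstar}
 m_*(s)=s^{(1-p)/2}\cos\bigl(\tfrac12\mu\log s\bigr)
\end{equation}
is a positive solution on $[e^{-\beta},e^\beta]$. Equation \eqref{eq:ode} is
invariant under dilations of $s$. Applying \eqref{eq:general-upper} to a
dilate of $m_*$ proves (a).

For (b), use the solution $m_1$ given by
\begin{multline}\label{eq:m1}
 m_1(e^b)=e^{(1-p)b/2}\Bigl[
 \cosh\frac{\beta(p-1)}2\,\frac{\cos(\mu b/2)}{\cos(\mu\beta/2)}\\
 +\sinh\frac{\beta(p-1)}2\,\frac{\sin(\mu b/2)}{\sin(\mu\beta/2)}\Bigr],
\end{multline}
where the quotient of sines means $b/\beta$ if $\mu=0$. It satisfies
$m_1(e^{\pm\beta})=1$, and $m_1(1)$ is the right side of \eqref{eq:sharp}. The
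function $u=(m_1-1)/m_*$ vanishes at $e^{\pm\beta}$, and
\[
 \bigl(s^pm_*^2u'\bigr)'=-\frac{p^2}4s^{p-2}m_*\le0 .
\]
Therefore $u\ge0$, that is, $m_1\ge1$ on $[e^{-\beta},e^\beta]$. Now (b)
follows from \eqref{eq:general-upper}.
\end{proof}

\section{Local estimates and the chord-arc condition}\label{sec:local}

The bounds of the last section concern a whole period. They apply on every
scale because the welding problem is local, in the sense of
Lemma~\ref{lem:basic}(c).

\begin{proposition}[Reverse H\"older inequality]\label{prop:local}
Let $\psi\in\K_\beta$ and $0<p<p_\beta$. For every compact interval $I$ and
$0<y\le|I|$,
\begin{equation}\label{eq:local}
 \frac1{|I|}\int_I|G_\psi'(x+iy)|^p\,dx
 \le C(\beta,p)\left(\frac{\delta_\psi(I)}{|I|}\right)^p .
\end{equation}
In particular, if $\beta<\pi$, then
\begin{equation}\label{eq:line-chord-arc}
 \length G_\psi(I)\le C(\beta)\,\delta_\psi(I).
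\end{equation}
\end{proposition}

\begin{proof}
Translate and dilate the graph of $\psi$, with the same factor in both
variables. This preserves the class $\K_\beta$. By Lemma~\ref{lem:basic}(b),
we may thus assume that $I=[2\pi/3,4\pi/3]$. Then $\delta_\psi(I)\ge c$ by
quasisymmetry.

Let $\psi_1\in\K_\beta$ be the map whose derivative is the periodic extension
of $\psi'|_{[0,2\pi]}$. A constant multiple of $\psi_1$ is a lift, and the
logarithm of its derivative has oscillation at most $2\beta$.
Lemma~\ref{lem:basic}(b) and Proposition~\ref{prop:upper}(a) give
\[
 \int_0^{2\pi}|G_{\psi_1}'(x+iy)|^p\,dx\le C,\qquad y>0 .
\]
By Lemma~\ref{lem:basic}(c), the map $\Psi=G_\psi\circ G_{\psi_1}^{-1}$ is
conformal on $G_{\psi_1}((0,2\pi)\times\R)$. By normality, this domain
contains the $c$-neighborhood of $G_{\psi_1}(I\times[0,|I|])$, and
$|\Psi|\le C$ on that neighborhood. Here $c$ and $C$ depend only on $\beta$.
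Cauchy's estimate shows that $|G_\psi'|\le C|G_{\psi_1}'|$ on
$I\times(0,|I|]$. This proves \eqref{eq:local}.

If $\beta<\pi$, we may take $p=1$. Let $y\to0$ and use the lower
semicontinuity of length to obtain \eqref{eq:line-chord-arc}.
\end{proof}

Multiplying $\psi$ by a positive constant does not change its welding curve.
So \eqref{eq:line-chord-arc} shows that every bi-Lipschitz increasing
homeomorphism of $\R$ with $\osc\log\psi'<2\pi$ is the welding of a chord-arc
curve through $\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}\textup{(i)}]
Choose $\beta<\pi$ with $\osc\log\varphi'\le2\beta$. A constant multiple of
the lift $\varphi$ lies in $\K_\beta$, so $G(\R)$ satisfies
\eqref{eq:line-chord-arc}. This curve is invariant under translation by $2\pi$
and lies in a strip $|\Im w|\le C(\beta)$. We may assume that
$\Gamma=\exp(iG(\R))$.

Given $z_1,z_2\in\Gamma$, choose $w_1,w_2\in G(\R)$ with $e^{iw_j}=z_j$ and
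$|\Re(w_1-w_2)|\le\pi$. Then $|w_1-w_2|\le C|z_1-z_2|$. The subarc of $G(\R)$
between $w_1$ and $w_2$ has length at most $C|w_1-w_2|$. Its image is a path
in $\Gamma$ from $z_1$ to $z_2$ of length at most $C|z_1-z_2|$. Hence $\Gamma$
is chord-arc.
\end{proof}

\section{Rapid oscillations and sharpness}\label{sec:sharp}

Fix $\beta>0$, $p\in\R$ and $T\in(0,\infty]$, and let
\[
 R=\{w=s+iv\in\C:\ e^{-\beta}\le s\le e^\beta,\ |v|\le T\}.
\]
The case $T=\infty$ will give Theorem~\ref{thm:means}. A finite $T$ is needed
only for Theorem~\ref{thm:harmonic}.

Call a trigonometric polynomial $\Phi(x)=1+\sum_{j\ge1}c_je^{ijx}$
\emph{admissible} if its values on $\R$ lie in the interior of $R$. It defines
the real-analytic lift
\[
 \varphi_\Phi(x)=\int_0^x\Re\Phi(u)\,du .
\]
Let $\K(R)$ be the uniform closure of the set of these lifts. It is a compact
subset of $\K_\beta$. If $T=\infty$, it consists of all lifts in $\K_\beta$.
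Indeed, it suffices to approximate $\varphi'$ by convex combinations of its
Fej\'er means with the constant $1$.

A \emph{weight} is a function $n\in C^3(R)$ which is bounded together with its
derivatives up to order three and satisfies $\inf_Rn>0$. We put
\[
 \I(\Phi)=\frac1{2\pi}\int_0^{2\pi}|G_{\varphi_\Phi}'(x)|^p\,n(\Phi(x))\,dx
\]
and
\begin{equation}\label{eq:generator}
 \Lp n=s^2(n_{ss}+n_{vv})+ps\,n_s+\frac{p^2}4n .
\end{equation}
For functions of $s$ alone, $\Lp$ is the operator in \eqref{eq:ode}.

\subsection{A single oscillation}
For small real $a$, let $G^a$ and $F^a$ be the welding maps of the lift
$\chi_a(x)=x+a\sin x$. If $w=s+iv$ and the closed disk of center $w$ and
radius $|a|s$ lies in $R$, define
\[
 S_an(w)=\frac1{2\pi}\int_0^{2\pi}|(G^a)'(u)|^p\,n(w+as\,e^{iu})\,du .
\]

\begin{lemma}\label{lem:cell}
There is $a_0>0$ such that $(G^a)'(u)$ is smooth in
$(a,u)\in[-a_0,a_0]\times\R$, and for every weight $n$,
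\begin{equation}\label{eq:cell}
 S_an(w)=n(w)+\frac{a^2}4\Lp n(w)+O(|a|^3)
\end{equation}
uniformly in $w$.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth function on $\R$, equal to $1$ on $[-1,1]$ and to $0$
outside $[-2,2]$. For small complex $a$, the map $z+a\eta(\Im z)\sin z$ is
quasiconformal. Its dilatation depends holomorphically on $a$ and vanishes for
$|\Im z|<1$. Solve the Beltrami equation with this coefficient in $\Hm$ and
with coefficient zero in $\Hp$, fixing $0$ and $2\pi$. By the Ahlfors--Bers
theorem \cite{AB}, the solution is holomorphic in $(a,z)$ for $\Im z>-1$. For
real $a$ it agrees with $G^a$ on $\overline\Hp$, by the uniqueness of the
welding. This proves the smoothness.

Differentiating $G^a=F^a\circ\chi_a$ at $a=0$ gives
$\dot G=\dot F+\sin u$ on $\R$. The function $\dot G$ has only nonnegative
frequencies, and $\dot F$ has only nonpositive ones. Hence
$\dot G'=\frac12e^{iu}$, and
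\[
 \log|(G^a)'(u)|=\frac a2\cos u+O(a^2).
\]
The left side has mean value zero. So the mean value of $|(G^a)'|^p$ is
$1+p^2a^2/16+O(|a|^3)$. By Taylor's formula, the mean value of
$n(w+ase^{iu})-n(w)$ is $\frac14a^2s^2(n_{ss}+n_{vv})+O(|a|^3)$. The product of
this difference with $|(G^a)'|^p-1$ has mean value
$\frac14a^2ps\,n_s+O(|a|^3)$. Adding the three contributions gives
\eqref{eq:cell}.
\end{proof}

\subsection{Inserting a high frequency}
Put $d(w)=\dist(w,\partial R)$. Let $\Phi$ be admissible, let $s=\Re\Phi$, and
let $\alpha$ be a real trigonometric polynomial such that
\[
 |\alpha|<d(\Phi),\qquad |a|\le a_0,\qquad\text{where }a=\alpha/s.
\]
For $N$ larger than the degree of $\alpha$, the polynomial
\[
 \Phi_N(x)=\Phi(x)+\alpha(x)e^{iNx}
\]
is admissible. Write $\varphi=\varphi_\Phi$ and $\varphi_N=\varphi_{\Phi_N}$.
Then $\varphi_N\to\varphi$ uniformly.

\begin{lemma}[Separation of scales]\label{lem:separation}
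For every weight $n$,
\begin{equation}\label{eq:separation}
 \liminf_{N\to\infty}\I(\Phi_N)\ge
 \frac1{2\pi}\int_0^{2\pi}|G_\varphi'(x)|^p\,S_{a(x)}n(\Phi(x))\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Put $X=\log|G_\varphi'|$, $X_N=\log|G_{\varphi_N}'|$ and $x_j=2\pi j/N$. Let
$\overline X_N$ be the step function whose value on $[x_j,x_{j+1})$ is the mean
value of $X_N$ there.

\emph{Step 1: behavior on one cell.} We claim that
\begin{equation}\label{eq:blowup}
 X_N(x_j+u/N)=\overline X_N(x_j)+\log|(G^{a(x_j)})'(u)|+o(1),
\end{equation}
uniformly in $j$ and $u\in[0,2\pi]$. It suffices to prove this along any
sequence of pairs $(N,j)$ for which $N\to\infty$ and $x_j$ converges to a
point $x_*$. The rescaled maps
\[
 \psi_N(u)=N\bigl(\varphi_N(x_j+u/N)-\varphi_N(x_j)\bigr)
\]
belong to $\K_\beta$. They are entire functions, and
\[
 \psi_N'(u)=s(x_j+u/N)+\alpha(x_j+u/N)\cos u .
\]
Thus $\psi_N$ converges to $\psi_*=s(x_*)\chi_{a(x_*)}$ locally uniformly in
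$\C$. By Lemma~\ref{lem:basic}(a), the maps $G_{\psi_N}$ and $F_{\psi_N}$
converge locally uniformly to $G_{\psi_*}$ and $F_{\psi_*}$.

There is $\rho>0$ such that $\Re\psi_N'>0$ on $[-1,8]\times[-\rho,0]$ for all
large $N$. Hence $\psi_N$ maps $[-1,8]\times[-\rho,0)$ into $\Hm$. On this
rectangle the continuations $F_{\psi_N}\circ\psi_N$ of $G_{\psi_N}|_{\Hp}$ are
defined and converge uniformly. By Cauchy's formula,
$G_{\psi_N}'\to G_{\psi_*}'$ uniformly on $[0,2\pi]$.

By Lemma~\ref{lem:basic}(b), $G_{\psi_*}'=(G^{a(x_*)})'$ on $\R$, and
$\log|G_{\psi_N}'(u)|$ differs from $X_N(x_j+u/N)$ by a constant. Since
$\log|(G^a)'|$ has mean value zero, averaging in $u$ identifies this constant
up to $o(1)$. This proves \eqref{eq:blowup}.

Let $w(x)=S_{a(x)}n(\Phi(x))$, a positive continuous function. We also have
$\Phi_N(x_j+u/N)=\Phi(x_j)+\alpha(x_j)e^{iu}+o(1)$ uniformly. Integrating over
each cell and summing gives
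\begin{equation}\label{eq:summed}
 \I(\Phi_N)=\frac{1+o(1)}{2\pi}\int_0^{2\pi}e^{p\overline X_N}w\,dx .
\end{equation}

\emph{Step 2: passage to the limit.} Proposition~\ref{prop:upper}, with the
exponents $\pm\frac12$, shows that $X_N$ is bounded in $L^2(0,2\pi)$. By
Lemma~\ref{lem:basic}(a), the harmonic extensions of $X_N$ to $\Hp$ converge
locally uniformly to that of $X$. Hence $X_N\to X$ weakly in $L^2$. The
operators of averaging over the cells are self-adjoint and tend strongly to
the identity, so $\overline X_N\to X$ weakly as well. By convexity,
\[
 e^{p\overline X_N}\ge e^{pX}\bigl(1+p(\overline X_N-X)\bigr).
\]
Inserting this into \eqref{eq:summed} proves \eqref{eq:separation}.
\end{proof}

\subsection{Lower bounds for the integral means}

\begin{proposition}\label{prop:lower}
Let $n$ be a weight with $\inf_R\Lp n>0$, and let $\mathcal U$ be a relatively
open subset of $\K(R)$. Then every admissible $\Phi$ with
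$\varphi_\Phi\in\mathcal U$ satisfies
\begin{equation}\label{eq:lower}
 \I(\Phi)\le\sup_{\partial R}n\cdot\sup_{\mathcal U}\M_p .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\M^*=\sup_{\mathcal U}\M_p$ is finite. Let $\I^*$ be the
supremum of $\I(\Phi)$ over admissible $\Phi$ with
$\varphi_\Phi\in\mathcal U$. It is finite, since $n$ is bounded.

Fix $\delta>0$. By Lemma~\ref{lem:cell}, there are $\gamma>0$ and
$\varepsilon\in(0,a_0)$ with $\varepsilon e^\beta<\delta/2$ such that
\[
 S_an(w)\ge n(w)+\gamma a^2
\]
whenever $|a|\le\varepsilon$ and the left side is defined. These constants do
not depend on $\Phi$.

Given $\Phi$ as above, with $s=\Re\Phi$, approximate the positive continuous
function $\min\{\frac34\varepsilon s,\frac12d(\Phi)\}$ uniformly by a real
trigonometric polynomial $\alpha$. If the approximation is close enough, then
$|\alpha|<d(\Phi)$ and $|\alpha|\le\varepsilon s$ everywhere, while
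$\alpha\ge\varepsilon s/2$ on the set where $d(\Phi)\ge\delta$. For large $N$
the lift $\varphi_N$ lies in $\mathcal U$. Lemma~\ref{lem:separation}
therefore gives
\[
 \I^*\ge\I(\Phi)+\frac{\gamma\varepsilon^2}{8\pi}
 \int_{\{d(\Phi)\ge\delta\}}|G_{\varphi_\Phi}'|^p\,dx ,
\]
where the integral is taken within one period. Along a maximizing sequence for
$\I$, this integral must tend to zero. It follows that
\[
 \I^*\le\M^*\sup\{n(w):w\in R,\ d(w)\le\delta\}.
\]
Letting $\delta\to0$ proves \eqref{eq:lower}.
\end{proof}

\begin{lemma}[Generic divergence]\label{lem:generic}
Let $p>0$. Suppose that $n_0\in C^3(R)$ is bounded together with its
derivatives up to order three, is positive in the interior of $R$, vanishes on
$\partial R$, and satisfies $\Lp n_0\ge0$. Then $\M_p=\infty$ on a dense
$G_\delta$ subset of $\K(R)$.
\end{lemma}

\begin{proof}
The sets $\{\M_p\le k\}$, $k\in\mathbb N$, are closed. By Baire's theorem, it
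suffices to show that they have empty interior. Suppose that $\M_p\le k$ on a
nonempty open set $\mathcal U$, and choose an admissible $\Phi$ with
$\varphi_\Phi\in\mathcal U$. For $\eta>0$ the weight $n=n_0+\eta$ satisfies
$\Lp n\ge\eta p^2/4$. Proposition~\ref{prop:lower} gives
\[
 0<\frac1{2\pi}\int_0^{2\pi}|G_{\varphi_\Phi}'|^p\,n_0(\Phi)\,dx\le\eta k .
\]
This is impossible for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:means}]
The upper bound in \eqref{eq:sharp} and the first assertion of (ii) are
contained in Proposition~\ref{prop:upper}. For the rest, take $T=\infty$.

Let $p<p_\beta$. If $p=0$, both sides of \eqref{eq:sharp} equal $1$. Otherwise
apply Proposition~\ref{prop:lower} with $\mathcal U=\K(R)$, $\Phi\equiv1$ and
$n=m_1(s)+\eta$, where $m_1$ is given by \eqref{eq:m1} and $\eta>0$. Since
$\Lp n=\eta p^2/4$ and $n=1+\eta$ on $\partial R$, we obtain
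\[
 m_1(1)+\eta\le(1+\eta)\sup_{\K(R)}\M_p .
\]
Letting $\eta\to0$ completes the proof of \eqref{eq:sharp}.

Let $p=p_\beta$. Then $\mu=\pi/\beta$, and the function $m_*$ in
\eqref{eq:mstar} is positive on $(e^{-\beta},e^\beta)$ and vanishes at both
endpoints. Lemma~\ref{lem:generic}, with $n_0=m_*(s)$, shows that
$\M_{p_\beta}=\infty$ for a generic lift in $\K_\beta$. The
$e^\beta$-bi-Lipschitz circle maps are parametrized homeomorphically by a
rotation and such a lift, so (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harmonic}]
Take $\beta=\log L>\pi$, $p=1$, a finite $T$, and
\[
 n_0(s+iv)=\cos\Bigl(\frac{\pi\log s}{2\beta}\Bigr)
 \cos\Bigl(\frac{\pi v}{2T}\Bigr).
\]
Then
\[
 \mathcal L_1n_0=\frac14\Bigl(1-\frac{\pi^2}{\beta^2}
 -\frac{\pi^2s^2}{T^2}\Bigr)n_0 ,
\]
which is nonnegative on $R$ if $T$ is large. Lemma~\ref{lem:generic} provides
$\varphi\in\K(R)$ with $\M_1(\varphi)=\infty$. One period of $G_\varphi(\R)$
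then has infinite length.

Choose admissible polynomials $\Phi_k$ with $\varphi_{\Phi_k}\to\varphi$. They
extend to bounded holomorphic functions on $\Hp$, with values in $R$ by the
maximum principle. The harmonic functions $u_k(z)=\Re\int_0^z\Phi_k$ thus
satisfy
\[
 e^{-\beta}\le\partial_xu_k\le e^\beta,\qquad|\partial_yu_k|\le T .
\]
A subsequence converges locally uniformly on $\overline\Hp$ to a function $u$
which is harmonic in $\Hp$, obeys the same bounds, and equals $\varphi$ on
$\R$. The map $z\mapsto u(z)+i\Im z$ is a harmonic bi-Lipschitz homeomorphism
of $\Hp$. It is the required extension of $\varphi$.
\end{proof}

\section{Hausdorff dimension at and beyond the threshold}\label{sec:dimension}

\subsection{An upper bound}
We use Astala's theorem \cite{Astala} in the following form: a
$K$-quasiconformal image of a planar set of Hausdorff dimension one has
dimension at most $2K/(K+1)$.

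\begin{proposition}\label{prop:dim-upper}
If $\beta\ge\pi$ and $\psi\in\K_\beta$, then
\[
 \dim_HG_\psi(\R)\le1+\tanh\frac{\beta-\pi}2 .
\]
\end{proposition}

\begin{proof}
Let $0<\lambda<\pi/\beta$ and $\psi_\lambda(x)=\int_0^x\psi'(u)^\lambda\,du$.
By Proposition~\ref{prop:local}, the curve $G_{\psi_\lambda}(\R)$ is locally
rectifiable. The map $\psi\circ\psi_\lambda^{-1}$ is $K$-bi-Lipschitz with
$K=e^{(1-\lambda)\beta}$. Hence $E_\psi\circ E_{\psi_\lambda}^{-1}$ is
$K$-quasiconformal, and so is $G_\psi\circ G_{\psi_\lambda}^{-1}$. Apply
Astala's theorem and let $\lambda\to\pi/\beta$.
\end{proof}

\subsection{Curves of dimension greater than one}
Any room above the threshold allows us to repeat a nonrectifiable example
inside itself.

\begin{proposition}\label{prop:dim-lower}
For every $\beta>\pi$ there is a lift $\psi\in\K_\beta$ with
$\dim_HG_\psi(\R)>1$.
\end{proposition}

\begin{proof}
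Since $p_\pi=1$, Theorem~\ref{thm:means} gives a lift $\varphi\in\K_\pi$ for
which $G_\varphi([\pi,3\pi])$ has infinite length. Put $I_0=[0,4\pi]$, and let
$\mathcal D_k$ be the partition of $I_0$ into $2^k$ equal intervals. Say that
$\psi\in\K_\beta$ is \emph{$k$-matched} if $\psi=\varphi$ at the endpoints of
all intervals of $\mathcal D_k$.

\emph{Step 1: a uniform gain in length.} We claim that for each $M>0$ there is
$k\ge2$ such that every $k$-matched $\psi$ satisfies
\begin{equation}\label{eq:gain}
 \sum_{I\in\mathcal D_k}\delta_\psi(I)\ge M\delta_\psi(I_0).
\end{equation}
If not, choose for each $k$ a $k$-matched map $\psi_k$ violating
\eqref{eq:gain}. A subsequence converges to some $\psi\in\K_\beta$ with
$\psi=\varphi$ on $I_0$. Refining a partition does not decrease the sum in
\eqref{eq:gain}. By Lemma~\ref{lem:basic}(a), all the dyadic sums for $\psi$
are therefore at most $M\delta_\psi(I_0)$, and $G_\psi(I_0)$ has finite
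length. By Lemma~\ref{lem:basic}(c), $G_\varphi([\pi,3\pi])$ then has finite
length too. This is a contradiction.

\emph{Step 2: iteration.} Choose $\kappa\in(0,1)$ so small that
\begin{equation}\label{eq:kappa}
 e^{-\beta}\le\frac{\sigma-\kappa}{1-\kappa}\le e^\beta
 \qquad\text{for }e^{-\pi}\le\sigma\le e^\pi .
\end{equation}
For an interval $I$, let $I^*$ be its closed initial subinterval of length
$\kappa|I|$. By quasisymmetry, $\delta_\psi(I^*)\ge c_0\delta_\psi(I)$ for all
$\psi\in\K_\beta$, where $c_0=c_0(\beta,\kappa)$. Fix $k$ as in Step 1 for
$M=2/c_0$.

Define a piecewise linear function $\psi_0$ on $I_0$ as follows. It agrees
with $\varphi$ at the endpoints of each $I\in\mathcal D_k$, has slope $1$ on
$I^*$, and is linear on the rest of $I$. By \eqref{eq:kappa}, all its slopes
lie in $[e^{-\beta},e^\beta]$. Its average slope on $I_0$ is $1$.

If a function has slope $1$ on an interval $J$, we may replace its graph over
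$J$ by a translated and dilated copy of the graph of $\psi_0$ with the same
endpoints. Call the $2^k$ copies of the intervals $I^*$ the \emph{children} of
$J$. Start with the identity on $[0,2\pi]$, make this replacement, repeat it
on all the children, and continue. The functions converge uniformly, and the
limit extends to a lift $\psi\in\K_\beta$.

Let $J$ be any interval of the construction. When the graph of $\psi$ is
translated and dilated so that its part over $J$ starts at the origin and lies
over $I_0$, the result is $k$-matched. Lemma~\ref{lem:basic}(b) and
\eqref{eq:gain} give $\sum_{J'}\delta_\psi(J')\ge2\delta_\psi(J)$, where $J'$
runs over the children of $J$. With $d=k/(k-1)>1$, H\"older's inequality
yields
\begin{equation}\label{eq:children}
 \sum_{J'}\delta_\psi(J')^d\ge2^{-k(d-1)}2^d\delta_\psi(J)^d
 =\delta_\psi(J)^d .
\end{equation}

\emph{Step 3: mass distribution.} Define a probability measure $\nu$ on
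$G_\psi([0,2\pi])$ by dividing the mass of $G_\psi(J)$ among the arcs
$G_\psi(J')$ in proportion to $\delta_\psi(J')^d$. By \eqref{eq:children},
$\nu(G_\psi(J))\le C\delta_\psi(J)^d$ for all $J$ in the construction.

Let $B$ be a disk of small radius $r$. On each branch of the construction,
select the first interval $J$ with $\delta_\psi(J)\le r$. The selected
intervals are disjoint and their images carry $\nu$. By quasisymmetry they
satisfy $\delta_\psi(J)\ge cr$. The disks having these intervals as diameters
are disjoint. Their images under $G_\psi$ have diameter at most $Cr$ and area
at least $cr^2$. So a bounded number of these images meet $B$, and
$\nu(B)\le Cr^d$. The mass distribution principle gives
$\dim_HG_\psi(\R)\ge d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Part (i) was proved in Section~\ref{sec:local}. The curve $\Gamma$ is similar
to $\exp(iG_\varphi(\R))$, so it has the same dimension as $G_\varphi(\R)$.
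Proposition~\ref{prop:dim-upper} with $\beta=\pi$ gives the first assertion of
(ii). The second is Theorem~\ref{thm:means}(ii) with $\beta=\pi$, because
$p_\pi=1$. Part (iii) is Proposition~\ref{prop:dim-lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semmes}]
A bi-Lipschitz $h$ satisfies $|h'|\in A_\infty$. So the two theorems of Liu
quoted in the introduction apply, and it remains to combine them with parts
(i) and (ii) of Theorem~\ref{thm:threshold}.
\end{proof}

\end{document}
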